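\documentclass[11pt, oneside]{amsart}
\usepackage[text={5.58in,8.5in},centering,letterpaper]{geometry}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Nn}{\mathcal N}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title{Knots bounding a unique homotopy-ribbon disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the homotopy-ribbon disks bounded by the pretzel knots $P(3,-3,r)$ with $r$ odd, a family that includes $6_1$ and $9_{46}$. Each of these knots bounds exactly one such disk up to topological isotopy, with no hypothesis on the group of the disk. This answers a finiteness question of Meier and Miller in the locally flat category; its smooth version remains open. In contrast, every slice knot with nontrivial Alexander polynomial bounds infinitely many slice disks modulo local knotting, which disproves a conjecture of theirs. We also show that the generalized stabilization distance is bounded on the slice disks of any fixed knot.
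\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

How many disks in $B^4$ can a knot in $S^3$ bound? Connected sum with 2--knots turns one disk into infinitely many, so one must restrict the disks or disregard local knots. A slice disk $D$ for $K$ is \emph{homotopy-ribbon} if the map $\pi_1(S^3\setminus K)\to\pi_1(B^4\setminus D)$ is onto, as it is for every ribbon disk. Two disks are \emph{isotopic modulo local knotting} if they become isotopic after each is summed with some 2--knot.

Meier and Zupan proved that every generalized square knot bounds infinitely many non-isotopic homotopy-ribbon disks~\cite{MZ}. Meier and Miller showed that these disks stay distinct modulo local knotting, and asked about the opposite behavior.

\begin{question}[{\cite[Section~1.1]{MM}}]\label{q:1}
Is there a nontrivial slice knot that bounds only finitely many homotopy-ribbon disks, up to isotopy rel boundary modulo local knotting?
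\end{question}

They conjectured that $6_1$ and $\#^k 9_{46}$ are examples, and indeed that these knots bound only finitely many slice disks of any kind in this sense.

The existing classifications make an assumption about the disk. Meier and Zupan treat fibered disks. Conway and Powell treat homotopy-ribbon disks whose group is $\Z$ or the Baumslag--Solitar group $BS(1,2)=\Z[1/2]\rtimes\Z$~\cite{CP}, building on Friedl and Teichner~\cite{FT}; see~\cite{Con} for other prescribed groups. For fibered knots, Casson and Gordon determine which groups can occur~\cite{CG}, but topological surgery is not known to work for those groups. As far as we know, the homotopy-ribbon disks of a nontrivial knot have never been listed completely, in either category.

We give such a list for infinitely many knots. For $r$ odd, let $K_r$ be the pretzel knot $P(3,-3,r)$. Up to mirror image, $K_{\pm1}=6_1$ and $K_{\pm3}=9_{46}$.

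\begin{theorem}\label{thm:main}
Every knot $K_r$ bounds exactly one locally flat homotopy-ribbon disk up to topological isotopy. Up to topological isotopy rel boundary, it bounds exactly two if $|r|\leq3$ and exactly one if $|r|\geq5$. Each class contains a smooth ribbon disk.
\end{theorem}

Question~\ref{q:1} therefore has a positive answer in the locally flat category, even without local knotting. Meier and Miller pose it for smooth isotopy, and we do not settle that version. Theorem~\ref{thm:main} shows that any further smooth homotopy-ribbon disk for $K_r$ would be an exotic copy of a known one.

Two more technical statements go into the proof. The first is the theorem of Conway and Powell.

\begin{theorem}[\cite{CP}]\label{thm:CP}
Let $D$ and $D'$ be locally flat homotopy-ribbon disks for $K$, both with group $BS(1,2)$. If the maps from the Alexander module of $K$ to the Alexander modules of $D$ and $D'$ have the same kernel, then $D$ and $D'$ are topologically isotopic rel boundary.
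\end{theorem}

The second is new, and removes the hypothesis on the group. In Section~\ref{sec:background} we define two homomorphisms $\psi_1,\psi_2\colon\pi'\to\Q$, where $\pi$ is the fundamental group of the zero-surgery on $K_r$ and $\pi'$ is its commutator subgroup.

\begin{theorem}\label{thm:group}
Let $D$ be a locally flat homotopy-ribbon disk for $K_r$, with exterior $X$. Then $X$ is aspherical, $\pi_1(X)\cong BS(1,2)$, and the kernel of $\pi\to\pi_1(X)$ is $\ker\psi_1$ or $\ker\psi_2$. The second case occurs only if $|r|\leq3$.
\end{theorem}

Our last step, the use of symmetries, follows~\cite{MZ}. There the disks are listed rel boundary by the vertical tori of a Seifert fibered zero-surgery, and the list is then divided by the symmetries of the knot. Here the zero-surgery has a single Seifert piece, whose two boundary tori are glued together. The knots $K_r$ are not fibered, so the loop theorem of~\cite{CG} does not apply. In its place we use $L^2$--homology to show that the gluing torus cannot be $\pi_1$--injective in a homotopy-ribbon disk exterior.

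The homotopy-ribbon hypothesis is essential.

\begin{theorem}\label{thm:slice}
Let $K$ be a smoothly slice knot with $\Delta_K\neq1$. Then $K$ bounds infinitely many smooth slice disks, no two of which are topologically isotopic modulo local knotting. None of them is topologically isotopic modulo local knotting to a homotopy-ribbon disk. For $K=K_r$, they can be chosen to induce the same kernel in $\pi_1(S^3\setminus K)$.
\end{theorem}

This disproves the conjecture above for every knot it names. It also settles two other problems of~\cite[Section~1.1]{MM}: a slice disk need not be homotopy-ribbon modulo local knotting, and the kernel does not determine a disk modulo local knotting.

The final question in~\cite[Section~1.1]{MM} concerns the generalized stabilization distance $d$ of Miller and Powell~\cite{MP}. Here $d(D,D')\leq k$ if the smooth disks $D$ and $D'$ become isotopic rel boundary modulo local knotting after $k$ one-handles are added to each. The question is whether $d$ can be unbounded on the disks of one knot. It cannot.

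\begin{theorem}\label{thm:distance}
For every smooth slice disk $D_0$ there is an integer $k$ such that $d(D,D_0)\leq k$ for all smooth slice disks $D$ with the same boundary. If $D_0$ is ribbon, then $k$ can be taken to be its number of bands. In particular, $d\leq2k$ on the slice disks of $\partial D_0$.
\end{theorem}

\section{The knots $K_r$ and some background}\label{sec:background}

\subsection{Disk exteriors and group rings}

Let $D$ be a locally flat slice disk for $K$, with exterior $X$. Then $Y=\partial X$ is the zero-surgery on $K$, and $X$ is homotopy equivalent to a finite complex with the homology of a circle. Put $\Lambda=\Q[t^{\pm1}]$. We use the following standard fact.

\begin{lemma}[{\cite[Proposition~2.11 and Theorem~4.4]{COT}}]\label{lem:half}
The module $H_1(X;\Lambda)$ is finite-dimensional over $\Q$. The image of $H_1(Y;\Lambda)$ in it has half the dimension of $H_1(Y;\Lambda)$.
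\end{lemma}

For a group $G$, let $\Z G\subset\Nn(G)\subset\Uu(G)$ denote the group ring, the group von Neumann algebra and the algebra of affiliated operators. The following properties can be found in~\cite[Chapter~8]{Luck}.
\begin{enumerate}
\item $\Uu(G)$ is an Ore localization of $\Nn(G)$.
\item $\Uu(G)$ is von Neumann regular. Thus finite complexes of finitely generated projective modules split, and their homology is finitely generated projective.
\item There is an additive dimension function with $\dim\Uu(G)=1$. It is positive on nonzero submodules of projective modules.
\item If $g\in G$ has infinite order, then $1-g$ is invertible in $\Uu(G)$.
\end{enumerate}

\subsection{The zero-surgery on $K_r$}

Write $r=2n+1$. The zero-surgery on $K_r$, cut along a torus, is the Seifert fibered exterior of the $(2,4)$ torus link~\cite{CC,BS}. We need the gluing map, so we compute the group directly, in the manner of~\cite{CT}.

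The knot $P(2k_1+1,2k_2+1,2k_3+1)$ bounds a punctured torus $F$ made of an upper disk, a lower disk and three twisted vertical bands. The complement of $F$ deformation retracts to a horizontal sphere with three punctures, one for each band. On this sphere, let $\ell_i$ be the path from the front of the diagram to the back that passes just to the right of the $i$th band. Let $\ell_0$ pass to the left of the first band, so that $\ell_0\simeq\ell_3$. The loops $x_i=\ell_i\ell_{i-1}^{-1}$ generate a free group of rank two, with $x_3x_2x_1=1$.

The core $\gamma_i$ of the $i$th band, directed downward, has push-offs $x_i^{k_i}\ell_i$ and $\ell_{i-1}^{-1}x_i^{k_i}$. The loops $u=\gamma_1\gamma_2^{-1}$ and $v=\gamma_2\gamma_3^{-1}$ form a basis of $\pi_1(F)$. Basing the negative push-offs along $\ell_1$, we get
\[
u^+=x_1^{k_1}x_2^{-k_2-1},\quad v^+=x_2^{k_2}x_3^{-k_3-1},\quad
u^-=x_1^{k_1+1}x_2^{-k_2},\quad v^-=x_2^{k_2}x_3^{-k_3}x_2 .
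\]

Now take $(k_1,k_2,k_3)=(1,-2,n)$. The curve $u$ is unknotted and has surface framing zero, so $K_r$ is a band sum of a two-component unlink and hence is ribbon. In the free basis $w=x_1x_2$, $c=x_2^{-1}w^{n+1}$, the push-offs become
\[
u^+=w,\qquad v^+=c^2w^{-n-1},\qquad u^-=wcwc^{-1},\qquad v^-=cw^{-1}.
\]
The longitude is $[u^+,v^+]=[u^-,v^-]=wc^2w^{-1}c^{-2}$. Set
\[
N=\langle c,w\mid wc^2w^{-1}c^{-2}\rangle,\quad h=c^2,\quad q=cw^{-1},\quad
T_0=\langle h,w\rangle,\quad T_1=\langle h,q\rangle .
\]
The element $h$ is central in $N$; it is the Seifert fiber. The groups $T_0$ and $T_1$ are free abelian of rank two, and each maps isomorphically onto a subgroup of index two in $H_1(N)=\Z^2$. Since $u^-=hq^{-2}$ in $N$, the group $\pi=\pi_1(Y)$ is the HNN extension of $N$ with $tT_0t^{-1}=T_1$ and
\begin{equation}\label{eq:gluing}
twt^{-1}=hq^{-2},\qquad tht^{-1}=h^{n+1}q^{-r}.
\end{equation}

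Let $\mathcal T$ be the Bass--Serre tree of this extension. Write $\pi_e\cong\Z^2$ for the stabilizer of an edge $e$. The stabilizer of a vertex $\nu$ is a conjugate of $N$; write $h_\nu$ for the corresponding conjugate of $h$.

\begin{lemma}\label{lem:tree}
If $e$ has endpoints $\nu$ and $\nu'$, then $\langle h_\nu,h_{\nu'}\rangle$ has finite index in $\pi_e$. If distinct edges $e$ and $e'$ meet at $\nu$, then $\pi_e\cap\pi_{e'}=\langle h_\nu\rangle$.
\end{lemma}

\begin{proof}
The first claim follows from~\eqref{eq:gluing}, since $r\neq0$. For the second, note that $N/\langle h\rangle\cong\Z/2*\Z$ splits both as $\langle c\rangle*\langle w\rangle$ and as $\langle c\rangle*\langle q\rangle$. So $\langle w\rangle$ and $\langle q\rangle$ are malnormal in this quotient. No nontrivial power of $q$ is conjugate into $\langle w\rangle$, because $q=cw^{-1}$ is cyclically reduced of length two in the first splitting.
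\end{proof}

The group $\pi'$ is the amalgam of the groups $t^iNt^{-i}$, so $H_1(\pi';\Q)=H_1(N;\Q)=\Q^2$. By~\eqref{eq:gluing}, $t$ acts on it by $w\mapsto2w$ and $c\mapsto\frac12(c+rw)$. Up to scale, there are exactly two nonzero homomorphisms $\pi'\to\Q$ that are eigenvectors for $t$. They are given by
\[
(\psi_1(c),\psi_1(w))=(1,0),\qquad (\psi_2(c),\psi_2(w))=\frac{(r,3)}{\gcd(r,3)},
\]
with eigenvalues $1/2$ and $2$ respectively. Both map $N$ onto $\Z$. Both map one of $T_0,T_1$ onto $\Z$ and the other onto $2\Z$. Both are nonzero on every conjugate of $h$.

\section{The group $\pi_1(B^4\setminus D)$}\label{sec:group}

Throughout this section, $D$ is a locally flat homotopy-ribbon disk for $K_r$ with exterior $X$. We write $G=\pi_1(X)$, and $\phi\colon\pi\to G$ is the surjection induced by inclusion. By Lemma~\ref{lem:half}, $H_1(G';\Q)$ is one-dimensional. Hence exactly one of $\psi_1,\psi_2$ descends to $G'$, and we call it $\psi$. In particular, every conjugate of $h$ has infinite order in $G$.

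The goal is to prove that $\phi$ is not injective on $T_0$. We start with a familiar use of $L^2$--homology; compare~\cite{Hil,PT}.

\begin{lemma}\label{lem:aspherical}
The exterior $X$ is aspherical. There is a resolution
\[
0\to F_2\to F_1\to F_0\to\Z\to0
\]
by finitely generated free $\Z G$--modules such that $\Uu(G)\otimes F_2\to\Uu(G)\otimes F_1$ is injective.
\end{lemma}

\begin{proof}
The pair $(X,Y)$ is 1--connected, so $H^k(X;M)\cong H_{4-k}(X,Y;M)=0$ for all $k\geq3$ and all $\Z G$--modules $M$. By~\cite{Wall}, the chain complex of the universal cover is chain homotopy equivalent to a complex $F_2\to F_1\to F_0$ with $F_2$ finitely generated and stably free. After adding a trivial summand, all three modules are finitely generated and free.

Let $f\colon\pi\to\Uu(G)$ be a 1--cocycle, where $\pi$ acts through $\phi$. Since $1-h$ acts invertibly, we can subtract a coboundary and assume $f(h)=0$. For $g\in N$, the equation $f(gh)=f(hg)$ gives $(1-h)f(g)=0$, so $f(g)=0$. As $tht^{-1}\in N$, we get
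\[
0=f(tht^{-1})=(1-tht^{-1})f(t),
\]
and so $f(t)=0$. Thus $H^1(\pi;\Uu(G))=0$. Because $\phi$ is onto, $H^1(G;\Uu(G))=0$ as well.

Also $H^0(G;\Uu(G))=0$, again because $1-h$ is invertible. The complex $\Uu(G)\otimes F_*$ splits, so its homology vanishes in degrees zero and one. Its Euler characteristic is $\chi(X)=0$, so its homology vanishes in degree two. This is the asserted injectivity. It follows that $F_2\to F_1$ is injective, so the universal cover of $X$ is acyclic.
\end{proof}

In particular, $G$ is torsion-free and has cohomological dimension at most two. The next lemma is the main step. It says that copies of $\Z^2$ in $G$ cannot be arranged in a nondegenerate cycle. Such a cycle exists in the product of two nonabelian free groups, so cohomological dimension alone is not enough.

\begin{lemma}\label{lem:cycle}
Let $g_1,\dots,g_m\in G'$, with indices taken modulo $m$. Suppose that $\psi(g_i)>0$ and that $A_i=\langle g_i,g_{i+1}\rangle$ is abelian for each $i$. If $A_1\cong\Z^2$, then $A_1\cap A_l$ has rank two for some $l\neq1$.
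\end{lemma}

\begin{proof}
Let $M=\langle g_1,\dots,g_m\rangle$, and rescale $\psi$ so that $\psi(M)\subset\Z$. Choose $o\in F_0$ with augmentation $1$. Choose $\varepsilon_i\in F_1$ and $\sigma_i\in F_2$ with
\[
\partial\varepsilon_i=(1-g_i)o,\qquad
\partial\sigma_i=(1-g_{i+1})\varepsilon_i-(1-g_i)\varepsilon_{i+1}.
\]
Consider the infinite chains
\[
\zeta_i=\sum_{j,k\geq0}g_i^jg_{i+1}^k\sigma_i,\qquad \zeta=\sum_{i=1}^m\zeta_i .
\]
They are locally finite because $\psi(g_i)>0$. We have
\[
\partial\zeta_i=\sum_{j\geq0}g_i^j\varepsilon_i-\sum_{k\geq0}g_{i+1}^k\varepsilon_{i+1},
\]
so $\partial\zeta=0$.

We claim that $\zeta=0$. Using coset representatives, regard $F_1$ and $F_2$ as free $\Z M$--modules. Let $L_2\subset F_2$ be the span of finitely many basis elements, chosen to contain every $\sigma_i$. Let $L_1\subset F_1$ be a similar span containing $\partial L_2$. Then $\partial\colon L_2\to L_1$ is right multiplication by a finite matrix $E$ over $\Z M$.

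Since $\Nn(M)\otimes_{\Z M}\Z G$ embeds in $\Nn(G)$, Lemma~\ref{lem:aspherical} shows that $E$ is injective over $\Nn(M)$. It is then injective over $\Uu(M)$, by clearing denominators. By regularity, there is a matrix $E'$ over $\Uu(M)$ with $EE'=I$.

For $0<s<1$, let $E(s)$ and $\zeta(s)$ be the results of substituting $s^{\psi(g)}g$ for each $g\in M$. The entries of $\zeta(s)$ are absolutely summable, so they lie in $\Nn(M)$, and $\zeta(s)E(s)=0$. It suffices to find one value of $s$ for which $E(s)$ is injective.

Choose $a$ so that $P(s)=s^aE(s)E'$ is a polynomial in $s$, say of degree $b$. Since $P(1)=I$, the polynomial $z^bP(1+1/z)$ in $z$ is monic. If $E(s)$ is not injective, then $z=1/(s-1)$ is an eigenvalue of the companion matrix of this polynomial, acting on a finitely generated free $\Uu(M)$--module. Eigenspaces for distinct real numbers are independent submodules, and each nonzero one has positive dimension. So there are only countably many such $s$. This proves the claim.

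The elements $o,\varepsilon_1,\varepsilon_2,\sigma_1$ define a chain map from the Koszul resolution of $A_1\cong\Z^2$ to $F_*$. This map induces an isomorphism on $H_2(A_1;\Z)=\Z$, so $\sigma_1$ has nonzero image in $\Z\otimes_{\Z A_1}F_2$. The group $G$ freely permutes the standard $\Z$--basis of $F_2$. Hence there is a basis element $\beta$ such that the coefficients of $\sigma_1$ on the orbit $A_1\beta$ have a nonzero sum $\kappa$. For all large $j$ and $k$, the coefficient of $g_1^jg_2^k\beta$ in $\zeta_1$ is $\kappa$.

Since $\zeta=0$, each of these basis elements lies in the support of some $\zeta_l$ with $l\neq1$. That support is contained in finitely many $A_l$--orbits, and each of them meets $A_1\beta$ in at most one orbit of $A_1\cap A_l$. A quadrant of $\Z^2$ cannot be covered by finitely many cosets of subgroups of rank at most one. So some $A_1\cap A_l$ has rank two.
\end{proof}

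We now examine the image $N_0=\phi(N)$ of the Seifert piece.

\begin{lemma}\label{lem:piece}
\leavevmode
\begin{enumerate}
\item If $H\leq G'$ has a central element $z$ with $\psi(z)\neq0$, then $H\cap\ker\psi$ is free.
\item If $\phi$ is not injective on $T_0$, then $\psi$ is injective on $N_0$.
\item If $\phi$ is injective on $T_0$, then $N_0$ is abelian or $\phi$ is injective on $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $G$ contains $(H\cap\ker\psi)\times\langle z\rangle$. So $H\cap\ker\psi$ has cohomological dimension at most one, and is free by the Stallings--Swan theorem~\cite{Swan}.

For the other two parts, we use the letters $c,w,q,h$ also for images under $\phi$. Put $\overline N=N_0/\langle h\rangle$. The free group $N_0\cap\ker\psi$ embeds in $\overline N$ as a normal subgroup with finite cyclic quotient. Hence finite subgroups of $\overline N$ are cyclic. By~\cite{KPS}, $\overline N$ acts on a tree with finite stabilizers and without inversions.

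(2) The conjugate groups $\phi(T_0)$ and $\phi(T_1)$ have rank one and contain $h$. Thus $c$, $w$ and $q=cw^{-1}$ all have finite order in $\overline N$, and each fixes a vertex. By Serre's lemma~\cite[Section~I.6.5]{Serre}, $\overline N$ fixes a vertex and is finite. So the free group $N_0\cap\ker\psi$ is trivial.

(3) Now $w$ and $q$ have infinite order in $\overline N$. So does $cw$, which is conjugate to $q^{-1}$ there. If $c$ and $w$ commute in $\overline N$, then their commutator in $N_0$ lies in $\langle h\rangle\cap\ker\psi=1$, and $N_0$ is abelian. Assume that they do not commute. We show that $\overline N=\Z/2*\Z$, which implies that $\phi$ is injective on $N$.

Let $U$ be the subtree fixed by $c$. A cyclic group contains at most one involution, so $U$ is disjoint from $wU$. Let $\alpha$ and $\alpha'$ be the shortest paths from $U$ to $wU$ and from $U$ to $w^{-1}U$. They have the same length $L>0$.

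We check that any two of the paths $\alpha,c\alpha,\alpha',c\alpha'$ overlap in length less than $L/2$. The paths $\alpha$ and $c\alpha$ share no edge, since $c$ moves the first edge of $\alpha$. The same holds for $\alpha'$ and $c\alpha'$. Suppose that $\alpha$ and $\alpha'$ overlap in length $\ell>0$. Then they start at the same point $p$, and they end at $wp$ and $w^{-1}p$. Because $w$ acts as a translation, $wp$ is farther from $w^{-1}p$ than from $p$. This says that $2L-2\ell>L$. The pair $c\alpha,\alpha'$ is handled in the same way using $cw$, and the remaining two pairs are translates of these by $c$.

Let $g$ be a reduced word in $\Z/2*\Z$ in which $w$ appears. It determines a path from $U$ to $gU$ that runs alternately along translates of $\alpha$ or $\alpha'$ and through translates of $U$. Less than half of each translate of $\alpha$ or $\alpha'$ cancels at either end. The tightened path is therefore a geodesic that begins by leaving $U$, so it does not end in $U$. Hence $g\neq1$ in $\overline N$.
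\end{proof}

\begin{proposition}\label{prop:compress}
The map $\phi$ is not injective on $T_0$.
\end{proposition}

\begin{proof}
Suppose that it is. By Lemma~\ref{lem:piece}(3), there are two cases.

First, assume that $N_0$ is abelian. Then $N_0\cong\Z^2$ contains $\phi(T_0)$ and $\phi(T_1)$ with finite index, so the groups $N_i=t^iN_0t^{-i}$ are all commensurable. The group $H=\langle N_{-k},\dots,N_k\rangle$ therefore has a central subgroup $\Z^2$ that contains a nontrivial power of $h$. By Lemma~\ref{lem:piece}(1), $H\cap\ker\psi$ is a free group with nontrivial center, so it is infinite cyclic. Thus $H$ is an extension of $\Z$ by $\Z$ whose center has rank two, and $H$ is abelian. Letting $k$ grow, we find that $G'$ is abelian of rank at least two. This contradicts $\dim H_1(G';\Q)=1$.

Next, assume that $\phi$ is injective on $N$. We claim that distinct edges of $\mathcal T$ have stabilizers with non-commensurable images in $G$. If not, choose a shortest geodesic edge path $e_0,\dots,e_m$, with $m\geq1$, such that $\phi(\pi_{e_0})$ and $\phi(\pi_{e_m})$ are commensurable. Lemma~\ref{lem:tree} gives $m\geq2$.

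For $1\leq i\leq m$, let $\nu_i$ be the common vertex of $e_{i-1}$ and $e_i$. Choose a power $g_i$ of $\phi(h_{\nu_i})$ with $\psi(g_i)>0$, and arrange that $g_m\in\phi(\pi_{e_0})$. In the notation of Lemma~\ref{lem:cycle}, we have
\[
A_l\subset\phi(\pi_{e_l})\quad(1\leq l<m),\qquad A_m\subset\phi(\pi_{e_0}).
\]
Moreover $A_1\cong\Z^2$ by Lemma~\ref{lem:tree}. By Lemma~\ref{lem:cycle}, $\phi(\pi_{e_1})$ is commensurable with $\phi(\pi_{e_l})$ for some $l\neq1$ with $0\leq l<m$. This contradicts the minimality of $m$ and proves the claim.

If $g\in\ker\phi$, then $\phi(\pi_{ge})=\phi(\pi_e)$ for every edge $e$. By the claim, $g$ fixes every edge. So $g\in T_0$, and hence $g=1$. Thus $\phi$ is an isomorphism. This is impossible, because $H_1(\pi';\Q)$ has dimension two and $H_1(G';\Q)$ has dimension one.
\end{proof}

\section{The proofs of Theorems~\ref{thm:group} and~\ref{thm:main}}\label{sec:proof}

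We keep the notation of Section~\ref{sec:group}.

\begin{proof}[Proof of Theorem~\ref{thm:group}]
Asphericity is Lemma~\ref{lem:aspherical}. By Proposition~\ref{prop:compress} and Lemma~\ref{lem:piece}(2), $\psi$ maps $N_0$ isomorphically onto $\Z$. One of $T_0,T_1$ maps onto $N_0$, and these groups are conjugate by $t$. So the cyclic groups $t^iN_0t^{-i}$ are nested. Their union is $G'$, and $\psi$ is injective on each of them. Hence $\psi$ identifies $G'$ with $\Z[1/2]$, on which $t$ acts by $2^{\pm1}$. Thus $G\cong BS(1,2)$, and $\ker\phi$ is $\ker\psi_1$ or $\ker\psi_2$.

It remains to bound $r$ when $\psi=\psi_2$. By duality, $H^3(X,Y;\Z G)\cong H_1(X;\Z G)=0$. So the composite
\[
H^2(X;\Z G)=H^2(G;\Z G)\to H^2(\pi;\Z G)\to H^2(Y;\Z G)
\]
is onto. The second arrow is injective, so the first is onto. The restriction $H^2(G;\Z G)\to H^2(N;\Z G)$ factors through $H^2(N_0;\Z G)$, which vanishes because $N_0\cong\Z$. Therefore $H^2(\pi;\Z G)\to H^2(N;\Z G)$ is zero.

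By the Mayer--Vietoris sequence of the HNN extension, a class in $H^2(N;\Z G)$ that vanishes on both $T_0$ and $T_1$ must then be zero. The ring $R=\Z[N_0]=\Z[y^{\pm1}]$ is a direct summand of $\Z G$ as an $N$--module. It follows that
\begin{equation}\label{eq:inject}
H^2(N;R)\to H^2(T_0;R)\oplus H^2(T_1;R)
\end{equation}
is injective.

Put $a=\psi_2(c)$ and $b=\psi_2(w)$, which are coprime. The one-relator presentation of $N$ is aspherical, since the relator is not a proper power. Its Fox derivatives in $R$ are $1-y^{2a}$ and $(y^b-1)(1+y^a)$. So
\[
H^2(N;R)\cong R/\bigl((1+y^a)(1-y)\bigr),
\]
which has rank $|a|+1$ as an abelian group. The rank of $H^2(T_i;R)$ is the index of $\psi_2(T_i)$ in $\Z$, so the target of~\eqref{eq:inject} has rank three. Hence $|a|\leq2$. Since $a=r/\gcd(r,3)$ is odd, we get $|a|=1$, and so $|r|\leq3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
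By Theorem~\ref{thm:group}, every homotopy-ribbon disk for $K_r$ has group $BS(1,2)$. Its kernel in $\pi$, and hence in the Alexander module, is determined by which of $\psi_1,\psi_2$ descends to the disk group. By Theorem~\ref{thm:CP}, there are at most two disks up to topological isotopy rel boundary, and at most one if $|r|\geq5$. The knot $K_r$ bounds a smooth ribbon disk $D$, so the case $|r|\geq5$ is complete.

For $|r|\leq3$ we let the symmetries of the knot act, as in~\cite{MZ}. The knots $6_1$ and $9_{46}$ are invertible. So there is an orientation-preserving diffeomorphism of $S^3$ that preserves $K_r$ and reverses its orientation. It is isotopic to the identity, and therefore extends to a diffeomorphism $\Phi$ of $B^4$ that is isotopic to the identity.

Since $\Phi$ reverses the meridian, $t$ acts on the rational Alexander modules of $D$ and $\Phi(D)$ by reciprocal eigenvalues. Hence these two ribbon disks have different kernels and represent both classes rel boundary. They are isotopic by construction.
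\end{proof}

\section{Slice disks that are not homotopy-ribbon}\label{sec:slice}

\subsection{The proof of Theorem~\ref{thm:slice}}

Let $D$ be a locally flat slice disk for $K$. Write $A_D$ for its rational Alexander module, and $B_D\subset A_D$ for the image of the rational Alexander module of $K$. Since $\Delta_K\neq1$, Lemma~\ref{lem:half} gives $B_D\neq0$.

Define the \emph{height} $\hgt(D)$ to be the largest $k\geq0$ with the following property: for some irreducible $p\in\Lambda$, the module $B_D\cap p^kA_D$ contains a nonzero element annihilated by a power of $p$. We have $\hgt(D)<\dim_\Q A_D<\infty$.

Summing $D$ with a 2--knot $S$ replaces $(A_D,B_D)$ by $(A_D\oplus A_S,B_D\oplus0)$. A homeomorphism of pairs preserves $(A_D,B_D)$ up to the substitution $t\mapsto t^{-1}$. So the height is invariant under topological isotopy modulo local knotting. If $D$ is homotopy-ribbon, then $A_D=B_D$, and $\hgt(D)<\frac12\deg\Delta_K$.

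\begin{proof}[Proof of Theorem~\ref{thm:slice}]
It suffices to construct smooth disks of arbitrarily large height. Let $D$ be a smooth slice disk for $K$, with group $G$ and meridian $\mu$. Choose a nonzero $b\in B_D$ that is annihilated by an irreducible polynomial $p$. Since $p$ divides $\Delta_K$, we can normalize it so that $p\in\Z[t]$ and $p(1)=1$. After scaling, $b$ is represented by an element $\beta\in G'$.

Fix $k\geq1$, and write $p^k=\sum a_it^i$. Form $B^4\#(S^1\times S^3)$ away from $D$, and let $x$ be the new generator of the fundamental group. Choose an embedded circle in the complement of $D$ that represents
\[
\omega=\beta^{-1}\prod_i\mu^ix^{a_i}\mu^{-i}\in G*\langle x\rangle .
\]
In $B^4\#(S^1\times S^3)$, this circle represents $x$, because $\sum a_i=1$. It is therefore isotopic to $S^1\times\{\mathrm{pt}\}$, and surgery on it gives $B^4$ again, rel boundary. The disk $D$ survives as a smooth slice disk $D_k$ for $K$, with
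\[
\pi_1(B^4\setminus D_k)=(G*\langle x\rangle)/\langle\!\langle\omega\rangle\!\rangle,
\qquad A_{D_k}=(A_D\oplus\Lambda x)/(p^kx-b).
\]
The map $A_D\to A_{D_k}$ is injective and carries $b$ to $p^kx$. Hence $\hgt(D_k)\geq k$.

If $K=K_r$, take $D$ to be a ribbon disk, so that $G\cong BS(1,2)$ is residually finite. By the theorem of Gerstenhaber and Rothaus~\cite{GR}, a residually finite group $G$ injects into $(G*\langle x\rangle)/\langle\!\langle\omega\rangle\!\rangle$ whenever $x$ has nonzero exponent sum in $\omega$. So every $D_k$ induces the same kernel in $\pi_1(S^3\setminus K)$ as $D$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:distance}}

We work smoothly. Puncturing $D_0$ gives a concordance $C$ from the unknot to $K=\partial D_0$. Let $\overline C$ be its reflection. Let $Z$ be the concordance from $K$ to itself that runs first through $\overline C$ and then through $C$.

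\begin{proof}[Proof of Theorem~\ref{thm:distance}]
The annuli $Z$ and $K\times I$ in $S^3\times I$ have the same boundary and are homologous. By Baykur and Sunukjian~\cite{BaySun}, they become isotopic rel boundary after some number $k$ of one-handles are added to each. This number depends only on $D_0$.

Let $D$ be any slice disk for $K$, and attach each annulus to $D$ in an outer collar of $B^4$. Attaching $K\times I$ gives $D$. The union $D\cup\overline C$ is a slice disk for the unknot, so it is the trivial disk summed with a 2--knot $S$. Attaching $Z$ therefore gives $D_0\#S$. Hence $D$ and $D_0\#S$ become isotopic rel boundary after $k$ one-handles are added to each, and $d(D,D_0)\leq k$.

Suppose now that $D_0$ is ribbon with $k$ bands. We use a picture like the one in~\cite{Zem}. The movie of $Z$ consists of $k$ band moves, $k$ deaths, the $k$ corresponding births, and the $k$ inverse band moves. Join each death to the corresponding birth by a one-handle. The result is the movie of $k$ band moves followed by their inverses, which is $K\times I$ with $k$ one-handles added. So this value of $k$ suffices.

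The bound $d\leq2k$ follows from the triangle inequality for $d$~\cite{MP}.
\end{proof}

\end{document}
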